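\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theorembodyfont{\rm}
\newtheorem{remark}{Remark}
\newenvironment{proof}{{\sc Proof:}}{{\hspace*{\fill} $\square$\\}}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\p{\partial}
\def\Lie{\mathcal{L}}
\def\tr{\operatorname{tr}}
\def\Div{\operatorname{div}}

\begin{document}

\title{Poisson germs that do not occur on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 4$ we give a homogeneous cubic Poisson structure on $\R^n$ whose germ at the origin is not the germ of any compactly supported Poisson structure. In particular, this germ occurs on no compact Poisson manifold. This answers the extension problem for Poisson germs in the negative. The dimension and the degree are both optimal, since all germs extend in dimension at most three, and polynomial structures of degree at most two extend by a theorem of Cavalcanti and M\u{a}rcu\c{t}. The obstruction depends only on a finite jet at one point, and it persists for twisted Dirac structures.
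\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The local theory of Poisson structures, which started with \cite{Weinstein}, has produced a large supply of singularities and normal forms \cite{DZ,CFM}. Much less is known about which of these appear on compact manifolds. A germ of a vector field can be placed on any manifold by multiplying it with a bump function, but this operation usually destroys the Jacobi identity of a bivector field. Let us call the germ of a Poisson structure at a point \textbf{extendable} if it is isomorphic to a germ of a compactly supported Poisson structure on some manifold. Here everything is $C^\infty$ and manifolds have no boundary. The \textbf{extension problem} asks whether all Poisson germs are extendable.

The known results are positive. In dimension at most three, bump functions do preserve the Jacobi identity. In higher dimensions the problem was studied by Cavalcanti and M\u{a}rcu\c{t} \cite{CaM}. They proved that a Poisson structure on $\R^n$ with polynomial coefficients of degree at most two can be modified outside a ball so as to have compact support. Their theorem covers all regular germs and all linearizable germs, and hence all germs whose linear part is compact semisimple \cite{Conn} or $\mathfrak{sl}_2(\C)$ \cite{MZ}. The general case was left open, and we are not aware of any earlier obstruction. In this paper we find one. We single out a class of zeros, called \textbf{focusing}, and show that through each of them passes a canonically parametrized curve of zeros that leaves every compact set in finite time (Theorem \ref{thm:main}).

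We then construct cubic Poisson structures with focusing zeros in all dimensions $n\geq 4$. This determines the dimensions and degrees in which the extension problem has a positive answer (Corollary \ref{cor:sharp}). We also show that allowing twisted Dirac structures does not remove the obstruction (Corollary \ref{cor:dirac}).

\vspace*{0.3cm}

The examples are easy to write down. On $\R^4$, with coordinates $(q,x,y,w)$ and with $f=x^2+y^2+w^2$, consider the brackets
\begin{equation}\label{eq:ex4}
\begin{aligned}
\{q,x\}&=2q(qy-wx), &\qquad \{x,y\}&=q(w^2-x^2-y^2),\\
\{q,y\}&=-2q(qx+wy), & \{x,w\}&=-fx-2qwy,\\
\{q,w\}&=-2qw^2, & \{y,w\}&=-fy+2qwx.
\end{aligned}
\end{equation}
For $n\geq 5$, let $(q,x_1,y_1,x_2,y_2)$ be the first five coordinates on $\R^n$, and consider
\begin{equation}\label{eq:ex5}
q\,(x_1^2+y_1^2+x_2^2+y_2^2)\sum_{j=1}^2\p_{x_j}\wedge\p_{y_j}\ -\ 2q^2\,\p_q\wedge\sum_{j=1}^2(x_j\p_{y_j}-y_j\p_{x_j}).
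\end{equation}

\begin{theorem}\label{thm:examples}
Formulas \eqref{eq:ex4} and \eqref{eq:ex5} define homogeneous cubic Poisson structures on $\R^n$, $n\geq 4$, whose germs at the origin are not extendable. In particular, no neighborhood of the origin is isomorphic to an open subset of a compact Poisson manifold.
\end{theorem}

One step of the method resembles the work of Cabrera, M\u{a}rcu\c{t} and Salazar on multiplicative forms \cite{CMS}. They rewrite a compatibility equation for a tensor as a cocycle condition, and solve it by integrating the cocycle along the flow of a spray. We study the Jacobi identity along a curve of zeros. The derivative of the linear part along the curve is a Poisson cocycle, the spray of the linear part has closed orbits, and integration over these orbits leaves ordinary differential equations for the low order jets. We do not need the theorems of \cite{CMS}: on a closed orbit, the integral is the classical averaging operator of normal form theory (see \cite{DZ}).

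Let us illustrate the obstruction on \eqref{eq:ex5}. The $q$-axis consists of zeros. At such a zero, the linearized Hamiltonian vector field of a function $h$ rotates with frequency $|X(h)|$, where $X=2q^2\p_q$. So $X$ is intrinsic up to sign, and it is bounded on any compact manifold. The coefficient $|q|$ turns out to be intrinsic as well, and along the flow of $X$ it obeys the Riccati equation
\[\dot q=2q^2,\]
whose positive solutions blow up. Two things must be proved to turn this into a contradiction. In any extension, the curve of zeros and the Riccati equation continue beyond the given germ (Propositions \ref{prop:cont} and \ref{prop:riccati}). Moreover, the curve cannot avoid the blow-up by ending at a more degenerate zero (Proposition \ref{prop:limit}).

\section{Propagation and blow-up of focusing zeros}

\subsection{Rotational and focusing zeros}

Let $(M,\pi)$ be a Poisson manifold of dimension $n\geq 4$. Our conventions are
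\[\{f,g\}=\pi(df,dg),\quad X_f=\pi^\sharp(df)=\{f,\cdot\},\quad (U\wedge V)(df,dg)=U(f)V(g)-U(g)V(f).\]
We write $O(j)$ for terms that vanish to order at least $j$.

Set $k=1$ if $n=4$, and $k=2$ if $n\geq 5$. On $\R^n$ we use coordinates $(t,z,w)$, where $z=(x_1,y_1,\ldots,x_k,y_k)\in\R^{2k}=\C^k$ and $w\in\R^{n-2k-1}$. For $n=4$ these are simply $(t,x,y,w)$. Denote
\[A=\sum_{j=1}^k(x_j\p_{y_j}-y_j\p_{x_j}),\quad \Lambda=\sum_{j=1}^k\p_{x_j}\wedge\p_{y_j},\quad u=\sum_{j=1}^k(x_j^2+y_j^2),\quad c=\p_t\wedge A.\]
Linear vector fields, such as $A$, will also be regarded as linear maps.

A zero $p$ of $\pi$ is \textbf{rotational} if $\pi=c+O(2)$ in some coordinates centered at $p$. The vector $X_p:=\p_t\in T_pM$ is its \textbf{frequency vector}. The zero is \textbf{focusing} if these coordinates can be chosen such that, in addition,
\begin{align}
\tfrac12\pi\wedge\pi&=\mu\,(u+\rho w^2)^2\,\p_t\wedge\p_x\wedge\p_y\wedge\p_w+O(5),\quad \mu\neq0,\ \rho>0, &&\text{if } n=4,\label{eq:foc4}\\
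\tfrac12\pi\wedge\pi&=q\,u\,\p_t\wedge A\wedge\Lambda+O(4),\quad q\neq 0, &&\text{if } n\geq5.\label{eq:foc5}
\end{align}
Changing the signs of $t$ and of all $y_j$ preserves the form of these conditions. It replaces $X_p$ by $-X_p$, and $q$ by $-q$.

\begin{lemma}\label{lem:frequency}
In any chart, the frequency vector of a rotational zero satisfies
\[X^iX^j=\kappa^{ij},\qquad \kappa^{ij}:=-\frac1{2k}\sum_{a,b}\p_a\pi^{ib}\,\p_b\pi^{ja}.\]
Hence it is well defined up to sign, and bounded on compact subsets of $M$. Around each rotational zero there is a nowhere vanishing smooth vector field $\widetilde X$ such that $X=\pm\widetilde X$ at all nearby rotational zeros.
\end{lemma}
\begin{proof}
The linearization of $X_h$ at $p$ annihilates $X_p$, and induces $X_p(h)A$ on $T_pM/\R X_p$. So the trace of its square is $-2k\,X_p(h)^2$, which is the formula. For the last claim take $\widetilde X=\kappa(\alpha,\cdot)/\kappa(\alpha,\alpha)^{1/2}$, where $\alpha$ is a constant covector with $\alpha(X_p)\neq0$.
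\end{proof}

Once the sign of $X_p$ is chosen, the linear part of $\pi$ determines the endomorphism $A$ of the \textbf{normal space} $\nu_p=T_pM/\R X_p$. For $n\geq5$, the number $q$ is then determined as well. Indeed, \eqref{eq:foc5} determines the trivector field $q\,u\,A\wedge\Lambda$ on $\nu_p$. The greatest common divisor of its components gives $u$ up to a positive factor, and $\Lambda$ is the unique bivector on the image of $A$ with $\Lambda(du,\cdot)=2A$. So $u\Lambda$ is determined, and hence so is $q$.

\subsection{Adapted coordinates}

Let $\gamma:I\to M$ be a smooth curve of rotational zeros with $\dot\gamma=X$. Along $\gamma$, the normal bundle is the sum of $\ker A$ and of the complex vector bundle $(\operatorname{im}A,A)$. Trivializing both and using an exponential map, we obtain a local diffeomorphism from a neighborhood of $I\times\{0\}$ in $I\times\R^{n-1}$ to $M$. We call $(t,z,w)$ \textbf{adapted coordinates}, and $(z,w)$ the normal variables. In these coordinates,
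\[\pi=\p_t\wedge E+P,\qquad E=A+E_2+\ldots,\qquad P=P_2+P_3+\ldots,\]
where $E$ and $P$ do not involve $\p_t$, and $E_j$, $P_j$ are homogeneous of degree $j$ in the normal variables, with coefficients depending on $t$.

For any bivector field written as $\p_t\wedge E+P$, the Jacobi identities of the triples $(t,a,b)$ and $(a,b,a')$, where $a,b,a'$ are normal variables, read
\begin{equation}\label{eq:jacobi}
\Lie_EP=\dot E\wedge E,\qquad\quad \dot P\wedge E+\mathcal J(P)=0.
\end{equation}
Here the dot stands for $\p_t$, and $\mathcal J(P)(da,db,da')$ is the cyclic sum of $P(dP^{ab},da')$.

Let $\mathfrak l$ be the Lie algebra of linear vector fields on $\R^{n-1}$ that commute with $A$. A $t$-dependent linear change $h(t)$ of the normal variables, commuting with $A$, gives new adapted coordinates. By the Leibniz rule, it has the effect
\begin{equation}\label{eq:gauge}
P_2\longmapsto h_*P_2+(\dot hh^{-1})\wedge A,\qquad \dot hh^{-1}\in\mathfrak l.
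\end{equation}

For $n=4$, in any chart $(t,x,y,w)$, we write $\frac12\pi\wedge\pi=F\,\p_t\wedge\p_x\wedge\p_y\wedge\p_w$, where
\[F=\pi^{tx}\pi^{yw}-\pi^{ty}\pi^{xw}+\pi^{tw}\pi^{xy}\]
is the \textbf{Pfaffian}. Since Hamiltonian vector fields preserve $\pi\wedge\pi$, every function $f$ satisfies
\begin{equation}\label{eq:pfaff}
X_f(F)=F\,\Div X_f.
\end{equation}

\subsection{Blow-up}

A \textbf{trajectory} is a smooth curve $\gamma$ of focusing zeros such that $\dot\gamma(t)=\pm X_{\gamma(t)}$ for all $t$. Along a trajectory we always choose the sign so that $X=\dot\gamma$. Our main result, whose proof occupies the next five subsections, is the following.

\begin{theorem}\label{thm:main}
Let $p$ be a focusing zero of a Poisson manifold $(M,\pi)$. Then there is a trajectory $\gamma:[0,T)\to M$, with $\gamma(0)=p$ and $T<\infty$, whose image is contained in no compact subset of $M$.
\end{theorem}

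A trajectory lies in the support of $\pi$, because the linear part of $\pi$ does not vanish along it. Therefore:

\begin{corollary}\label{cor:nofocusing}
A compactly supported Poisson structure has no focusing zeros.
\end{corollary}

\subsection{Cocycles and the flat spray}

The \textbf{flat spray} of the linear Poisson structure $c$ is the vector field $(v,\xi)\mapsto(c^\sharp_v\xi,0)$ on $T^*\R^n$. If $\xi$ is a multiple of $dt$, then $c^\sharp\xi$ is the same multiple of $A$, and the orbits of the spray are closed. Fix the positive multiple $\xi$ for which the flow $\phi^s$ of $c^\sharp\xi$ has minimal period one. For a tensor field $Z$, denote
\[\langle Z\rangle=\int_0^1(\phi^s)^*Z\ ds.\]
Then $\Lie_A\langle Z\rangle=\langle\Lie_AZ\rangle=0$.

A bivector field $Z$ is a \textbf{cocycle} if $[c,Z]=0$. In this case, contracting with $\xi$ gives $\Lie_{c^\sharp\xi}Z=-\Lie_{Z^\sharp\xi}\,c$. Integrating this relation along the flow, we obtain an explicit primitive:
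\begin{equation}\label{eq:primitive}
Z-\langle Z\rangle=\Lie_Bc,\qquad B=\int_0^1(1-s)\,(\phi^s)^*(Z^\sharp\xi)\ ds.
\end{equation}

Consider the following spaces of linear bivector fields on $\R^n$:
\[\mathcal T=\{\Lie_Bc\ :\ B\text{ a linear vector field}\},\qquad
\mathcal S_0=\begin{cases}(\R t+\R w)\,\p_x\wedge\p_y&\text{if }n=4,\\ 0&\text{if }n\geq5.\end{cases}\]
We have $\mathcal T\cap\mathcal S_0=0$, because the $\p_x\wedge\p_y$-component of $\Lie_Bc=[B,\p_t]\wedge A+\p_t\wedge[B,A]$ vanishes on $z=0$.

\begin{lemma}\label{lem:cocycle}
If $Q$ is a cocycle with homogeneous quadratic coefficients, then $\p_tQ\in\mathcal T\oplus\mathcal S_0$.
\end{lemma}
\begin{proof}
Since $\p_t$ preserves $c$, the linear bivector field $\p_tQ$ is a cocycle. By \eqref{eq:primitive}, it differs from $\p_t\langle Q\rangle$ by an element of $\mathcal T$. So we may assume that $Q$ is $A$-invariant. Write $Q=\p_t\wedge U+P$, where $U$ and $P$ do not involve $\p_t$. The cocycle condition is the linearization of \eqref{eq:jacobi} at $c$:
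\begin{equation}\label{eq:linjacobi}
\Lie_AP=\dot U\wedge A,\qquad\quad\dot P\wedge A=0.
\end{equation}
Since $A$ has two coprime components, a linear vector field $B$ with $B\wedge A=0$ is a constant multiple of $A$. As $\Lie_AP=0$, we get $\dot U=\lambda A$ with $\lambda\in\R$.

Invariance under the rotation $z\mapsto-z$ implies that $\dot P=\sum_a\p_{w_a}\wedge B_a+P'$, where the $B_a$ are linear vector fields on $\C^k$, and the coefficients of $P'$ are linear in $(t,w)$. Separating the equation $\dot P\wedge A=0$ according to the degree in $z$, we find that $B_a=\lambda_aA$ and $P'\wedge A=0$. The latter means that each value of $P'$ is annihilated by exterior multiplication with all vectors in $\R^{2k}$. This forces $P'=0$ if $k=2$, and $P'\in\mathcal S_0$ if $k=1$. Finally,
\[\p_tQ-P'=V\wedge A=-\Lie_{tV}\,c\in\mathcal T,\qquad\text{where } V=\lambda\p_t+\textstyle\sum_a\lambda_a\p_{w_a}.\]
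\end{proof}

\subsection{Continuation of the zeros}

\begin{proposition}\label{prop:cont}
Through every focusing zero $p$ passes a smooth curve $\gamma$ of rotational zeros, with $\gamma(0)=p$ and $\dot\gamma=X$. If $n=4$, the $3$-jet of the Pfaffian vanishes along $\gamma$.
\end{proposition}
\begin{proof}
We work in a chart as in the definition of a focusing zero. Choose a complement $\mathcal S_1$ of $\mathcal T\oplus\mathcal S_0$ in the space of linear bivector fields, and let $\mathrm{pr}$ be the projection onto $\mathcal S_1$. The map $(h,\sigma)\mapsto h_*(c+\sigma)$, from $GL_n(\R)\times(\mathcal S_0\oplus\mathcal S_1)$ to linear bivector fields, is a submersion at $(1,0)$. Using a local section, we find for $p'$ near $p$ matrices $h(p')$, smooth in $p'$ and with $h(p)=1$, such that the linear Taylor term of $\pi$ in the affine chart $v\mapsto p'+h(p')v$ lies in $c+\mathcal S_0\oplus\mathcal S_1$.

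Let $\gamma(\tau)$ be the integral curve through $p$ of the vector field $p'\mapsto h(p')\p_t$. Let $\pi_j(\tau)$ be the Taylor term of degree $j$ of $\pi$ in the affine chart at $\gamma(\tau)$, and write $\pi_1=c+\sigma$, with $\sigma=\sigma_0+\sigma_1$ and $\sigma_i\in\mathcal S_i$. For the first claim we have to show that $\pi_0$ and $\sigma$ vanish for small $\tau$. They do so at $\tau=0$. Below, $C$ denotes constants that are independent of small $\tau$.

By the choice of $\gamma$,
\[\frac{d\pi_j}{d\tau}=\p_t\pi_{j+1}+\Lie_B\pi_j,\qquad B=h^{-1}\frac{dh}{d\tau}.\]
In particular, $d\pi_0/d\tau=\p_t\sigma+\Lie_B\pi_0$ and $d\sigma_1/d\tau=\mathrm{pr}(\p_t\pi_2+\Lie_B\sigma)$. By Lemma \ref{lem:cocycle}, the linear map $Q\mapsto\mathrm{pr}(\p_tQ)$ vanishes on the kernel of $Q\mapsto[c,Q]$, so $|\mathrm{pr}(\p_t\pi_2)|\leq C|[c,\pi_2]|$. The quadratic part of the Jacobi identity is $[c,\pi_2]=-[\sigma,\pi_2]-[\pi_0,\pi_3]$. Therefore
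\begin{equation}\label{eq:gronwall}
\Big|\frac{d\pi_0}{d\tau}\Big|+\Big|\frac{d\sigma_1}{d\tau}\Big|\leq C\,(|\pi_0|+|\sigma_0|+|\sigma_1|).
\end{equation}
If $n\geq5$, then $\sigma_0=0$, and Gronwall's lemma finishes the proof.

Let $n=4$. Let $F_j(\tau)$ be the Taylor terms of the Pfaffian in the same affine charts, and set
\[\epsilon=|\pi_0|+|\sigma_1|+|F_0|+|F_1|+|F_2|+|F_3|.\]
Then $\epsilon(0)=0$. We claim that $|\sigma_0|\leq C\epsilon$. Write $\sigma_0=\ell\,\p_x\wedge\p_y$, and let $W$ be the plane $x=y=0$, on which $c$ vanishes. The formula for the Pfaffian gives
\[\big|F_3|_W-\ell\cdot\pi_2^{tw}|_W\big|\leq C(|\pi_0|+|\sigma_1|).\]
So it suffices to show that the polynomial $\pi_2^{tw}|_W$ is nonzero at $\tau=0$. There $\pi_2$ is a cocycle, and the first equation in \eqref{eq:linjacobi}, restricted to $W$, gives $\pi_2^{xw}|_W=\pi_2^{yw}|_W=0$. Hence $\pi_2^{tw}\pi_2^{xy}=F_4=\mu\rho^2w^4$ on $W$, and the claim follows.

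Next, $dF_j/d\tau=\p_tF_{j+1}+B(F_j)-(\tr B)F_j$. To estimate the first term, use \eqref{eq:pfaff} with $f=x$. The constant term of $X_x$ is bounded by $C|\pi_0|$, and its linear term differs from $y\p_t$ by at most $C|\sigma|$. So the part of degree $j+1$ of \eqref{eq:pfaff} gives
\[|y\,\p_tF_{j+1}|\leq C\,(|\pi_0|+|\sigma|+|F_0|+\ldots+|F_j|).\]
Thus $|dF_j/d\tau|\leq C\epsilon$ for $j\leq3$. Together with \eqref{eq:gronwall} and Gronwall's lemma, this gives $\epsilon=0$, and hence also $\sigma_0=0$.
\end{proof}

\subsection{The Riccati equation}

\begin{proposition}\label{prop:riccati}
For small times, the curve from Proposition \ref{prop:cont} is a trajectory. Every trajectory carries a canonical nowhere vanishing function $\vartheta$, which changes sign when time is reversed, and satisfies
\begin{equation}\label{eq:riccati}
\dot\vartheta=\vartheta^2.
\end{equation}
If $n\geq5$, then $\vartheta=-2q$. If $n=4$, there are adapted coordinates along the whole trajectory in which
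\begin{equation}\label{eq:normal4}
P_2=-\tfrac12\dot\rho\,w^2\,\p_x\wedge\p_y,\qquad F=\mu\,(u+\rho w^2)^2+O(5),
\end{equation}
with $\mu\neq 0$ constant and $\rho=\rho(t)>0$, and then $\vartheta=\dot\rho/\rho$.
\end{proposition}
\begin{proof}
Let $\gamma$ be either a trajectory or a short piece of the curve from Proposition \ref{prop:cont}. Take adapted coordinates along $\gamma$ in which \eqref{eq:foc4} or \eqref{eq:foc5} holds at $t=0$. The quadratic part of the first equation in \eqref{eq:jacobi} says that $P_2$ is $A$-invariant.

\smallskip
\emph{The case $n\geq5$.} Here $\frac12\pi\wedge\pi=\p_t\wedge A\wedge P_2+O(4)$. Since $q$ is intrinsic, the statement is local in $t$. The nonzero components of $A$ are four independent linear functions. So exterior multiplication by $A$, on polynomial multivector fields, is a Koszul complex that is exact in degrees below four (this is de Rham's division lemma \cite{deRham}). After averaging, it follows that the kernel of $\wedge A$ on invariant quadratic bivector fields on $\R^{n-1}$ is $\mathfrak l\wedge A$.

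Choose a complement $\mathcal C$ of this kernel that contains $u\Lambda$, and a linear map $\beta$ with values in $\mathfrak l$ such that $Q+\beta(Q)\wedge A\in\mathcal C$ for all invariant $Q$. Solving $\dot h=\beta(h_*P_2)h$ with $h(0)=1$, and applying \eqref{eq:gauge}, we arrange that $P_2(t)\in\mathcal C$ for small $t$. Then $P_2(0)=q(0)\,u\Lambda$. The cubic part of the second equation in \eqref{eq:jacobi} is
\[\dot P_2\wedge A+\mathcal J(P_2)=0.\]
As $\wedge A$ is injective on $\mathcal C$, a solution with values in $\mathcal C$ is determined by its initial value. We have $\mathcal J(u\Lambda)=2u\,\Lambda\wedge A$. So the solution is $P_2=q(t)\,u\Lambda$, with $\dot q=-2q^2$. This proves all claims for $n\geq 5$.

\smallskip
\emph{The case $n=4$.} Let $R=x\p_x+y\p_y$, and let $F_j$ be the part of $F$ of degree $j$ in the normal variables. An invariant $P_2$ has the form
\[P_2=(b\,w^2+b_1u)\,\p_x\wedge\p_y+w\,(b_2A+b_3R)\wedge\p_w.\]
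Since $0=F_3=-b_3uw$, we have $b_3=0$. Now use \eqref{eq:gauge} with $\dot hh^{-1}=-b_1R+b_2w\p_w$. The maps $h_*$ do not change $b_1$ and $b_2$, and $R\wedge A=u\,\p_x\wedge\p_y$. So we obtain, on the whole interval,
\[P_2=b\,w^2\,\p_x\wedge\p_y.\]
In these coordinates, $X_x=y\p_t+O(2)$ and $X_y=-x\p_t+O(2)$, and
\begin{equation}\label{eq:div}
\Div X_x=O(2),\qquad \Div X_y=O(2).
\end{equation}
Equation \eqref{eq:pfaff} with $f=t$ shows that $F_4$ is $A$-invariant, so it is a quadratic form in $u$ and $w^2$. With $f=x$, its part of degree five is $y\dot F_4+bw^2\p_yF_4=0$, that is,
\[\dot F_4+2b\,w^2\,\p_uF_4=0.\]
This is a linear ODE for $F_4$. Its solution is $F_4=\mu(u+\rho w^2)^2$, with $\mu$ constant and $\dot\rho=-2b$. So $\gamma$ is a trajectory, and \eqref{eq:normal4} holds.

It remains to prove \eqref{eq:riccati}. Write
\[\langle E_2\rangle=(e\,w^2+e_1u)\,\p_w+w\,(e_2R+e_3A).\]
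Evaluating the Pfaffian on the $w$-axis gives $eb=\mu\rho^2$, so $e$ and $b$ never vanish. The cubic part of the first equation in \eqref{eq:jacobi} is $\Lie_AP_3+\Lie_{E_2}P_2=\dot E_2\wedge A$. Integration along the flow $\phi^s$ removes $P_3$:
\[\Lie_{\langle E_2\rangle}P_2=\p_t\langle E_2\rangle\wedge A.\]
The components of this equation along $\p_x\wedge\p_y$ and $\p_x\wedge\p_w$ are
\[2b(e-e_2)\,w^3+2be_1\,uw=\dot e_2\,uw,\qquad\quad -2be_1\,w^2y=(\dot e\,w^2+\dot e_1u)\,y.\]
The first gives $e_2=e$ and $\dot e=2be_1$. The second gives $\dot e=-2be_1$. So $e$ is constant, and $\dot\rho=-(2\mu/e)\rho^2$. Hence $\vartheta=\dot\rho/\rho=-(2\mu/e)\rho$ satisfies \eqref{eq:riccati}.

Finally, by \eqref{eq:gauge}, a change of normal frame that preserves the form of $P_2$ has $\dot hh^{-1}\in\R A$. It multiplies $\rho$ by a constant, so $\vartheta$ is canonical.
\end{proof}

We call a trajectory \textbf{forward} if $\vartheta>0$.

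\subsection{Limits of trajectories}

\begin{proposition}\label{prop:limit}
Let $\gamma:[0,T)\to M$ be a forward trajectory with $T<\infty$. If $\gamma(t)$ converges to a point $p_\infty$ as $t\to T$, then $p_\infty$ is a focusing zero.
\end{proposition}
\begin{proof}
We may assume that $\gamma$ stays in a compact subset of one fixed chart. All norms refer to the Euclidean metric of this chart, and we identify $\nu$ with $X^\perp$. The norm of a homogeneous polynomial is its supremum on the unit ball. Constants $C$ do not depend on $t$, and $f\approx g$ means that $C^{-1}g\leq f\leq Cg$. For homogeneous polynomials of fixed degrees, $f$ scalar and $G$ vector valued, compactness of the unit spheres gives
\begin{equation}\label{eq:product}
|fG|\approx|f|\,|G|.
\end{equation}

Let $\pi_j(t)$ be the Taylor terms of $\pi$ at $\gamma(t)$ in the fixed chart. They are bounded, and $|\dot\pi_1|\leq C|X|$. Regard $\pi_1$ as the linear map $v\mapsto X\wedge A(v)$. Its singular values $s_1\geq s_2\geq\ldots$ are $s_j=|X|a_j$, where $a_1\geq a_2\geq\ldots$ are those of $A:\nu\to\nu$. Singular values are Lipschitz functions of the matrix, so
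\begin{equation}\label{eq:lipschitz}
|\dot s_j|\leq C|X|\qquad\text{almost everywhere.}
\end{equation}
On its $2k$-dimensional image, $A$ satisfies $A^{-1}=-A$, so the singular values of this restriction come in reciprocal pairs. Hence $a_k\geq1$, and $|\dot s_k|\leq Cs_k$. Since $T<\infty$, we conclude that
\begin{equation}\label{eq:sk}
s_k\geq C^{-1}.
\end{equation}

\smallskip
\emph{The case $n\geq5$.} At $\gamma(t)$, take coordinates as in \eqref{eq:foc5}. They give linear maps $z:\nu\to\C^2$ and $\iota:\C^2\to\nu$, with $z\iota=1$ and $A=\iota Jz$, where $J$ is multiplication by $i$. Rescaling $z$ does not change $u\Lambda$, so we may assume that $z$ has operator norm one, that is, $|u|=1$. Let $\iota_1\geq\ldots\geq\iota_4$ be the singular values of $\iota$. Then $\iota_4\geq1$ and $a_j\leq\iota_j$.

For a unit vector $\zeta\in\C^2$, the trivector $J\zeta\wedge\Lambda$ on $\C^2$ is a unit volume element of $\zeta^\perp$. Choose $\zeta$ to be a singular vector of $\iota$ for $\iota_4$, and evaluate $A\wedge\Lambda$ at the unit vector $\iota(\zeta)/\iota_4\in\nu$. We obtain
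\[|A\wedge\Lambda|\geq\iota_1\iota_2\iota_3/\iota_4\geq\iota_1\iota_2.\]
The cubic term of $\frac12\pi\wedge\pi$ is $\pi_1\wedge\pi_2=X\wedge A\wedge\pi_2$. So \eqref{eq:foc5} says that $q\,u\,A\wedge\Lambda$ is the projection of $A\wedge\pi_2$ to $\wedge^3\nu$. With \eqref{eq:product}, this gives
\begin{equation}\label{eq:key5}
|q|\,\iota_1\iota_2\leq Ca_1.
\end{equation}
Along a forward trajectory $|q|$ increases, so it is bounded below. Since $a_1\leq\iota_1$, we get $a_2\leq\iota_2\leq C$. By \eqref{eq:sk}, $|X|=s_2/a_2\geq C^{-1}$, and hence $a_1=s_1/|X|\leq C$. Now \eqref{eq:key5} shows that $q$ and $\iota$ are bounded. Along some sequence $t_i\to T$, the data $X,z,\iota,q$ converge. The limits satisfy $X\neq0$, $q\neq0$ and $z\iota=1$. The formulas for $\pi_1$ and $\pi_1\wedge\pi_2$ pass to the limit, so $p_\infty$ is focusing.

\smallskip
\emph{The case $n=4$.} Take adapted coordinates as in \eqref{eq:normal4}. Note that $\dot\rho=\vartheta\rho$ is positive and increasing. We also denote by $x,y,w$ the differentials of these coordinates at $\gamma(t)$. They are $t$-dependent linear forms on $\R^4$ that annihilate $X$. Let $\lambda(t)$ be the determinant of the adapted frame at $\gamma(t)$, and let $*$ denote contraction with the volume form of the fixed chart. Then
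\begin{equation}\label{eq:star}
*X=\lambda\,x\wedge y\wedge w,\qquad *\pi_1(v)=-\lambda\,\big(x(v)\,x+y(v)\,y\big)\wedge w.
\end{equation}
The Taylor expansion of the Pfaffian in the fixed chart starts with $\lambda\mu(u+\rho w^2)^2$. We bound these data in four steps.

\emph{Step 1: $|\lambda|\approx1$.} In the fixed chart, the divergence of $X_f$ is $Y(f)$, where $Y^i=\sum_j\p_j\pi^{ij}$. The vector field $Y$ vanishes at rotational zeros. Comparing the two volume forms and using \eqref{eq:div}, we see that the linear terms of $Y(x)$ and $Y(y)$ at $\gamma(t)$ are $(\dot\lambda/\lambda)y$ and $-(\dot\lambda/\lambda)x$. They are bounded by $C|x|$ and $C|y|$, respectively. Adding the two inequalities gives $|\dot\lambda/\lambda|\leq C$.

\emph{Step 2: $|w|\approx1$, and $x,y,\rho$ are bounded.} Let $a$ be a normal variable, with Taylor expansion $a^{(1)}+a^{(2)}+\ldots$ at $\gamma(t)$ in the fixed chart. Then $X(a^{(1)})=0$ and $X(a^{(2)})=\dot a^{(1)}$. So, for two normal variables $a$ and $b$, the quadratic term of $\{a,b\}$ is
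\[\pi_2(a^{(1)},b^{(1)})+\dot a^{(1)}\,A(b^{(1)})-\dot b^{(1)}\,A(a^{(1)}).\]
Comparing with \eqref{eq:normal4}, we obtain three identities between quadratic forms:
\begin{equation}\label{eq:frame}
\dot w\,y=\pi_2(w,x),\qquad\dot w\,x=-\pi_2(w,y),\qquad\dot u=-\dot\rho\,w^2-2\pi_2(x,y).
\end{equation}
By \eqref{eq:product}, the first two give $|\dot w|(|x|+|y|)\leq C|w|(|x|+|y|)$. So $|\dot w|\leq C|w|$, and $|w|\approx1$. By the third, $g=u+\rho w^2$ satisfies $\dot g=2\rho w\dot w-2\pi_2(x,y)$. Hence
\[\tr g=|x|^2+|y|^2+\rho|w|^2\]
has bounded logarithmic derivative. It is therefore bounded, and so are $x$, $y$ and $\rho$.

\emph{Step 3: $D:=|x\wedge y|^2\geq C^{-1}(T-t)$.} Regarding $u$ as a symmetric matrix, we have $2D=(\tr u)^2-\tr(u^2)$. Since $|\pi_2(x,y)|\leq C\sqrt D$, the third identity in \eqref{eq:frame} gives
\[\dot D=\tr u\,\tr\dot u-\tr(u\dot u)\leq-\dot\rho\,\big(|x\wedge w|^2+|y\wedge w|^2\big)+C\sqrt D.\]
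By \eqref{eq:sk}, \eqref{eq:star} and the first two steps, $|x\wedge w|+|y\wedge w|\geq C^{-1}$. Also $\dot\rho\geq\dot\rho(0)>0$. So there are constants $\delta,C>0$ such that
\[\dot D\leq-2\delta+C\sqrt D.\]
If $D(t)\leq(\delta/C)^2$, then $\dot D\leq-\delta$ on all of $[t,T)$. As $D$ stays nonnegative, this forces $D(t)\geq\delta(T-t)$. Thus $D(t)\geq\min\{(\delta/C)^2,\delta(T-t)\}$ for all $t$.

\emph{Step 4: $|X|\geq C^{-1}$.} The parallelogram spanned by $x\wedge w$ and $y\wedge w$ has area $|w|\,|x\wedge y\wedge w|$. So \eqref{eq:star} gives
\[s_1s_2=\lambda^2\,|x\wedge y|\,|w|\,|x\wedge y\wedge w|\approx\sqrt D\,|X|.\]
Since $s_1\approx1$, we have $s_2\approx\sqrt D\,|X|$. By \eqref{eq:lipschitz} and Step 3,
\[|\dot s_2|\leq C\,s_2/\sqrt{T-t}.\]
The factor $1/\sqrt{T-t}$ is integrable. So $s_2$ is bounded below, and hence so is $|X|$.

Along some sequence $t_i\to T$, the data $X,x,y,w,\lambda,\rho$ converge. The limits satisfy $X\neq0$, $\lambda\neq0$ and $\rho>0$, and by \eqref{eq:star} the limits of $x,y,w$ are independent. The formulas for $\pi_1$ and for the $4$-jet of the Pfaffian pass to the limit, so $p_\infty$ is focusing.
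\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

\begin{proof}
By Propositions \ref{prop:cont} and \ref{prop:riccati}, a trajectory passes through $p$. Reversing time if necessary, we assume that it is forward. By Lemma \ref{lem:frequency}, trajectories are locally integral curves of $\widetilde X$ or of $-\widetilde X$, so they are determined by their initial velocity. Let $\gamma:[0,T)\to M$ be the maximal continuation of ours. By \eqref{eq:riccati},
\[\frac1{\vartheta(t)}=\frac1{\vartheta(0)}-t,\]
and therefore $T\leq1/\vartheta(0)<\infty$.

Suppose that $\gamma$ stays in a compact set. By Lemma \ref{lem:frequency} its speed is bounded, so it converges to a point $p_\infty$ as $t\to T$. By Proposition \ref{prop:limit}, $p_\infty$ is a focusing zero, so a trajectory $\gamma'$ passes through it. After possibly reversing $\gamma'$, both $\gamma$ and $\gamma'$ are, near $p_\infty$, integral curves of the same smooth vector field. Hence $\gamma'$ continues $\gamma$ beyond $T$, which contradicts maximality.
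\end{proof}

\subsection{Some remarks}

\begin{remark}[Curves of rotational zeros can end]
Proposition \ref{prop:limit} does not follow from the form of the linear part alone. By \eqref{eq:jacobi},
\[\p_t\wedge(x\p_y-ty\p_x)-\tfrac12y^2\,\p_x\wedge\p_y\]
is a Poisson structure on $\R^4$. The points of the $t$-axis with $t>0$ are rotational zeros, with $X=\pm\sqrt t\,\p_t$. The flow of $-\sqrt t\,\p_t$ reaches the origin in finite time, and there the linear part is nilpotent.
\end{remark}

\begin{remark}[The origin of the pole]
For $n=5$ and $t=1/(2q)$, the structure \eqref{eq:ex5} becomes $\p_t\wedge A+\frac1{2t}u\Lambda$. Away from $z=0$, reduction by the circle action at level $t$ gives a Poisson structure of the form $\bar\pi/t$. If $(G,\omega)$ is a local symplectic groupoid of $\bar\pi$, then $(G,t\omega)$ is one of $\bar\pi/t$. This is the simplest of the deformations by closed IM-2-forms described in \cite{CMS}. The multiplicative form varies linearly, as in the theorem of Duistermaat and Heckman \cite{DH}, and the Poisson tensor acquires a pole.
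\end{remark}

\begin{remark}[Stabilization]
Let $A,A',A''$ generate the action of $SU(2)$ on $\C^2$. On the dual of $\mathfrak{su}(2)\ltimes\C^2$, the Poisson structure transverse to the spheres in $\mathfrak{su}(2)^*$ is $\p_t\wedge A\pm\frac1{2t}A'\wedge A''$. It comes from the rational solution of the classical dynamical Yang--Baxter equation \cite{EV}, which in rank one is a Riccati equation. Since $A\wedge A'\wedge A''=\pm u\,A\wedge\Lambda$, the zeros on the $t$-axis are focusing. By the splitting theorem \cite{Weinstein} and \cite{CaM}, the product of such a germ with a symplectic plane is extendable. So a non-extendable germ can become extendable after stabilization.
\end{remark}

\begin{remark}[Growth at infinity]
On $\R^n$, a bound on the first derivatives of $\pi$ bounds the frequency vector, by Lemma \ref{lem:frequency}. So Theorem \ref{thm:main} also shows that a globally Lipschitz smooth Poisson structure on $\R^n$ has no focusing zeros.
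\end{remark}

\section{Applications}\label{sec:appl}

We first check that \eqref{eq:ex4} and \eqref{eq:ex5} are Poisson structures with focusing zeros. Both come from the same construction: multiply a standard contact or symplectic structure, regarded as a Jacobi structure, by the square of the distance to the origin, and take the Poissonization \cite{Lichnerowicz}. We then draw the consequences for the extension problem.

\subsection{A cubic structure in dimension at least five}

The bivector field \eqref{eq:ex5} is $\pi=q\,u\Lambda-2q^2\p_q\wedge A$. On $q>0$, in the coordinate $t=1/(2q)$, it equals $\p_t\wedge A+q(t)\,u\Lambda$, with $\dot q=-2q^2$. Since $u\Lambda$ is $A$-invariant and $\mathcal J(u\Lambda)=2u\,\Lambda\wedge A$, both equations \eqref{eq:jacobi} hold. The Jacobi identity is polynomial in the original coordinates, so it holds on all of $\R^n$. Moreover,
\[\tfrac12\pi\wedge\pi=q\,u\,\p_t\wedge A\wedge\Lambda+\tfrac12q^2u^2\,\Lambda\wedge\Lambda.\]
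So every point of the positive $q$-axis is a focusing zero.

\subsection{A cubic structure in dimension four}

On $(0,\infty)\times\R^3$, with coordinates $(r,\xi,\eta,\zeta)$, consider the brackets
\[\{r,\xi\}=\{r,\eta\}=0,\quad\{r,\zeta\}=2,\quad\{\xi,\eta\}=\frac1r,\quad\{\xi,\zeta\}=-\frac\xi r,\quad\{\eta,\zeta\}=-\frac\eta r.\]
They define a symplectic structure, with Darboux coordinates $(r/2,\zeta,\sqrt r\xi,\sqrt r\eta)$. The function $t=r(\xi^2+\eta^2+\zeta^2)/2$ satisfies
\[\{t,\xi\}=-\eta+\zeta\xi,\qquad\{t,\eta\}=\xi+\zeta\eta,\qquad\{t,\zeta\}=\zeta^2.\]
On the set $t>0$, introduce the coordinates
\[q=\frac1{2t},\qquad(x,y,w)=(q\xi,q\eta,q\zeta).\]
They identify this set with $\{q>0,\ f>0\}\subset\R^4$, and $1/r=f/q$. The Leibniz rule now gives the six brackets \eqref{eq:ex4}. For example,
\[\{x,w\}=q^2\{\xi,\zeta\}-2q^3\big(\xi\{t,\zeta\}-\zeta\{t,\xi\}\big)=-fx-2qwy.\]
So \eqref{eq:ex4} satisfies the Jacobi identity on an open set, and hence everywhere.

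At a point $(q_0,0,0,0)$ with $q_0>0$, the structure vanishes and has linear part $-2q_0^2\,\p_q\wedge A$. Its Pfaffian is
\[\{q,x\}\{y,w\}-\{q,y\}\{x,w\}+\{q,w\}\{x,y\}=-2q^2(x^2+y^2+w^2)^2.\]
So again every point of the positive $q$-axis is a focusing zero.

\subsection{The extension problem}

In both examples, every neighborhood of the origin contains focusing zeros. Together with Corollary \ref{cor:nofocusing}, this proves Theorem \ref{thm:examples}. Combining it with the known positive results, we obtain:

\begin{corollary}\label{cor:sharp}
All germs of Poisson structures on $\R^n$ are extendable if and only if $n\leq3$. All germs of polynomial Poisson structures of degree at most $d$ on $\R^n$ are extendable if and only if $n\leq3$ or $d\leq2$.
\end{corollary}
\begin{proof}
The conditions are necessary by Theorem \ref{thm:examples}. For $d\leq2$, sufficiency is the theorem of \cite{CaM} recalled in the Introduction. For $n\leq3$, let $\chi$ be a bump function. Then $[\chi\pi,\chi\pi]$ is a multiple of $\pi^\sharp(d\chi)\wedge\pi=\frac12i_{d\chi}(\pi\wedge\pi)$, which vanishes. So $\chi\pi$ is a compactly supported extension.
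\end{proof}

Being focusing is a condition on the $3$-jet of $\pi$ if $n=4$, and on its $2$-jet if $n\geq5$. So, although every Lie algebra is the linear part of a compactly supported Poisson structure \cite{CaM}, in each dimension $n\geq5$ there is a $2$-jet of a Poisson structure that occurs on no compact Poisson manifold.

\subsection{Twisted Dirac structures}

A pole of a Poisson tensor can often be removed by passing to its graph, which may extend as a Dirac structure. This does not help here. Let $L\subset TM\oplus T^*M$ be a Dirac structure twisted by a closed 3-form $H$ \cite{SW}, and consider the closed set
\[Z=\{p\in M\ :\ L_p=T^*_pM\}.\]
Around a point of $Z$, the gauge transformation by a suitably signed local primitive of $H$ turns $L$ into the graph of a Poisson structure, whose zeros are the points of $Z$. Any Poisson structure whose graph is a local gauge transform of $L$ will be called a \textbf{local representative} of $L$.

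\begin{corollary}\label{cor:dirac}
If $M$ is compact, then no local representative of $L$ has a focusing zero. In particular, the germs from Theorem \ref{thm:examples} occur on no compact twisted Dirac manifold, even up to gauge transformations.
\end{corollary}
\begin{proof}
Near $Z$, two local representatives are related, as matrices, by $\pi'=(1+\pi B)^{-1}\pi$, for a 2-form $B$. Equivalently, $\pi'=g\pi g^T$, where $g=(1+\pi B)^{-1/2}$ is the identity on $Z$. So, at points of $Z$, the structures $\pi$ and $\pi'$ have the same linear part, and $\pi\wedge\pi$ and $\pi'\wedge\pi'$ have the same leading Taylor term. Hence focusing zeros, frequency vectors and trajectories do not depend on the representative.

The same holds for $\vartheta$. Indeed, for normal variables $a,b$ of adapted coordinates,
\[(\pi'-\pi)(da,db)=\pm B(X_a,X_b)+O(3)=O(3),\]
because the linear terms of $X_a$ and $X_b$ are both multiples of $\p_t$. So the two representatives have the same $P_2$.

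The proof of Theorem \ref{thm:main} uses only equation \eqref{eq:riccati} and statements that are local in $M$. It therefore applies to trajectories in the compact set $Z$, and shows that $Z$ contains no focusing zero.
\end{proof}

\end{document}
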